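\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Pt}{\mathcal{P}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Instability criteria and optimal tails for stochastic differential equations with degenerate damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study stochastic differential equations in $\R^n$ whose drift is an energy-conserving quadratic field $B$ minus a damping $Ax$ with nontrivial kernel. We give two criteria for the existence of a stationary measure, both in terms of the orbits of $B$ that never leave $\ker A$. The first is for volume-preserving $B$. It allows arbitrary dynamics in the kernel and arbitrarily slow linear growth. The second is for spectrally unstable equilibria and gives a moment of order $\exp(\gamma|x|^{3/2})$, where the exponent $3/2$ is optimal.

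As the main application we prove that, for a generic Euler-type nonlinearity in dimension $n\ge4$, damping a single mode gives a unique, exponentially mixing stationary measure. Existence was conjectured by Bedrossian, Blumenthal, Callis and Liss, who needed to damp more than a third of the modes. For Lorenz-96 we raise the number of undamped modes from two to about $3n/5$.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

In models of turbulent flow, energy is supplied to some degrees of freedom and removed from others. A statistically steady state can exist only if the nonlinearity carries the energy from the first group to the second. It is hard to prove that this happens even in finite dimensions, where the standard setting is the equation
\begin{equation}\label{eq:SDE}
dx_t=B(x_t)\,dt-Ax_t\,dt+\sigma\,dW_t,\qquad x_t\in\R^n .
\end{equation}
Here $W$ is a standard Brownian motion in $\R^n$, the matrix $A$ is symmetric and positive semi-definite, and $\sigma\in\R^{n\times n}$ may be singular. The vector field $B$ is homogeneous quadratic and \emph{conservative}, meaning that $x\cdot B(x)=0$. Lorenz-96, shell models and Galerkin truncations of the Euler equations have nonlinearities of this kind.

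Solutions are global and define a Feller semigroup $\Pt_t$ with generator
\[
\Lg=\tfrac12\Lambda:\nabla^2+(B(x)-Ax)\cdot\nabla,\qquad \Lambda=\sigma\sigma^T .
\]
With $D(x)=x\cdot Ax$, It\^o's formula gives
\begin{equation}\label{eq:energy}
\E|x_t|^2+2\int_0^t\E D(x_s)\,ds=\E|x_0|^2+t\tr\Lambda .
\end{equation}
This controls time averages of the damped modes only. Mass may still escape to infinity along $\ker A$.

Bedrossian and Liss \cite{BL} excluded such an escape by showing that high-energy solutions which start near $\ker A$ dissipate a large amount of energy on average. For each type of dynamics in the kernel they built an approximate solution and followed it until it left. We keep their point of view, but we avoid following approximate solutions over long times. We use instead a second a priori estimate, which comes from the entropy balance, and an anti-concentration bound near unstable equilibria. A short argument from projective geometry then determines the dynamics in the kernel for generic $B$.

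\subsection{Main results}

Let $\phi_t$ be the flow of $\dot x=B(x)$, and let $L_x=\nabla B(x)$ be the Jacobian matrix of $B$. Write $\brak{x}=(1+|x|^2)^{1/2}$. Our hypotheses concern the compact invariant set
\[
\Sigma=\{u\in\mathbb S^{n-1}: A\phi_t(u)=0\text{ for all }t\in\R\}.
\]
The first theorem asks that perturbations in the forced directions grow, at any rate whatever, in a way that the damping can see.

\begin{theorem}\label{thm:general}
Suppose that $\nabla\cdot B=0$ on $\ker A$, and that every $\phi_t$-invariant probability measure $\nu$ on $\Sigma$ satisfies
\begin{equation}\label{eq:H}
\sup_{t\in\R}\int_\Sigma\|A\,\nabla\phi_t(u)\,\sigma\|\,\nu(du)=\infty .
\end{equation}
Then \eqref{eq:SDE} has a stationary measure. If $\sigma$ is invertible, the stationary measure is unique and has finite moments of all orders.
\end{theorem}

\begin{remark}
If the invariant measures on $\Sigma$ are carried by equilibria, it is enough that $t\mapsto Ae^{tL_u}\sigma$ be unbounded on $\R$ at each of them (Lemma~\ref{lem:equil}). The growth may be polynomial, and it may occur in backward time only.
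\end{remark}

\begin{remark}
Neither hypothesis can be deleted. For \eqref{eq:H} this follows from Theorem~\ref{thm:L96}(b) below. For the divergence condition take $B=(x_2^2,-x_1x_2)$, $A=\mathrm{diag}(0,1)$ and $\sigma=I$. Then $\Sigma=\{\pm e_1\}$ and \eqref{eq:H} holds. However $x_{t,1}\ge x_{0,1}+W_t^{(1)}$, so there is no stationary measure.
\end{remark}

For exponential instabilities no condition on the divergence is needed, and we can find the exact order of the tails. Let $\Pi_u^+$ be the spectral projection of $L_u$ associated with the eigenvalues of positive real part.

\begin{theorem}\label{thm:spectral}
\begin{enumerate}[label=(\alph*)]
\item Suppose that $B(u)=0$ and $\Pi_u^+\sigma\ne0$ for every $u\in\Sigma$. Let $\alpha=2$ if $\Sigma$ is empty and $\alpha=3/2$ otherwise. There are $\gamma,t_0,C>0$ such that $V(x)=\exp(\gamma\brak{x}^\alpha)$ satisfies
\begin{equation}\label{eq:drift}
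\Pt_{t_0}V\le\tfrac12V+C .
\end{equation}
In particular a stationary measure exists, and $V$ is integrable against every stationary measure.
\item Suppose that some $e\in\Sigma\cap\Ran\sigma$ satisfies $B(e)=0$ and $\sum_{k\ge0}L_e^k\Ran\sigma=\R^n$. There is $\gamma'<\infty$ such that $\int\exp(\gamma'|x|^{3/2})\,d\mu=\infty$ for every stationary measure $\mu$ with full support.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:compare}
The hypothesis of \cite[Theorem 1.1]{BL} implies $\Sigma=\emptyset$, so its polynomial moments become Gaussian ones. For the other comparisons with \cite{BL}, let $\sigma$ be invertible.
\begin{itemize}
\item Theorem~\ref{thm:spectral}(a) applies under the hypotheses of the first part of \cite[Theorem 1.3]{BL} and of \cite[Theorem 5.1]{BL}, the result used there for Sabra and Galerkin Navier--Stokes. Moments of order $p<2/3$ become a moment of order $\exp(\gamma|x|^{3/2})$.
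\item Theorem~\ref{thm:general} applies to the second part of \cite[Theorem 1.3]{BL}. Indeed, the hypothesis there makes the spectrum of $L_u$ imaginary for $u\in\ker A$, so $\nabla\cdot B(u)=\tr L_u=0$. Moments of order $p<1/3$ become all moments, and the cancellation condition and the uniform bound on Jordan bases are not needed.
\item Theorem~\ref{thm:general} also gives all moments for the triad of \cite[Theorem 1.6]{BL}, where $\Sigma$ consists of two saddles and the orbits joining them.
\end{itemize}
\end{remark}

We turn to generic nonlinearities. Let $\mathcal C_n$ be the vector space of conservative quadratic fields on $\R^n$, and let
\[
\mathcal B_n=\{B\in\mathcal C_n:\ \nabla\cdot B=0,\ B(e_j)=0\text{ for }1\le j\le n\}
\]
be the Euler-type class of Bedrossian, Blumenthal, Callis and Liss \cite{BBCL}. A property is \emph{generic} if it holds outside a proper algebraic subset, hence on an open dense set of full measure.

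\begin{theorem}\label{thm:generic}
Let $n\ge4$.
\begin{enumerate}[label=(\alph*)]
\item Generic $B\in\mathcal B_n$ have the following property. Suppose that $\ker A$ lies in a coordinate hyperplane and that $\Ran\sigma$ contains two coordinate vectors $e_i\ne e_j$. Then \eqref{eq:SDE} has a unique stationary measure $\mu$, and for some $\gamma,c,C>0$,
\[
\int e^{\gamma|x|^{3/2}}d\mu<\infty,\qquad
\|\Pt_t(x,\cdot)-\mu\|_{TV}\le Ce^{-ct}e^{\gamma\brak{x}^{3/2}} .
\]
If moreover $Ae_i=0$, then $\int e^{\gamma'|x|^{3/2}}d\mu=\infty$ for some $\gamma'<\infty$.
\item Fix any $A\neq0$. For generic $B\in\mathcal C_n$ and every $\sigma$ there is a stationary measure $\mu$, and $\int e^{\gamma|x|^2}d\mu<\infty$ for some $\gamma>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{BBCL}, existence, uniqueness and polynomial moments were proved for $\ker A=\mathrm{span}\{e_1,\dots,e_J\}$ with $J<2n/3$ and two forced modes. The remark after the main theorem there anticipates the full range $J<n$, which part (a) establishes. The restriction $n\ge4$ is necessary in (a). When $b_1b_2<0$, the field $(b_1x_2x_3,b_2x_1x_3,b_3x_1x_2)\in\mathcal B_3$ conserves $|b_2|x_1^2+|b_1|x_2^2$. If only $x_3$ is damped and $\sigma=I$, Lemma~\ref{lem:obstruction} shows that no stationary measure exists.
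\end{remark}

Our last result concerns a fixed nonlinearity, that of the Lorenz-96 model:
\begin{equation}\label{eq:L96}
B_j(x)=(x_{j+1}-x_{j-2})\,x_{j-1},\qquad j\in\mathbb Z/n\mathbb Z .
\end{equation}

\begin{theorem}\label{thm:L96}
Let $B$ be given by \eqref{eq:L96}, and let $\ker A=\mathrm{span}\{e_k:k\in U\}$.
\begin{enumerate}[label=(\alph*)]
\item Let $n\ge6$. Suppose that $U$ contains no set $\{k-1,k,k+2\}$, that $U$ omits four consecutive indices, and that $e_{k-2}\in\Ran\sigma$ for all $k\in U$. Then a stationary measure exists. If $\sigma$ is invertible, it is unique and has finite moments of all orders.
\item If $n=6$, only one mode is damped and $\sigma$ is invertible, then there is no stationary measure.
\end{enumerate}
\end{theorem}

\begin{remark}
The choice $U=\{1,2\}$ gives the existence statement of \cite[Theorem 1.5]{BL}, with the same two forced modes. One may also take for $U$ all $k\in[1,n-4]$ congruent to $1$, $2$ or $3$ modulo $5$. This leaves at least $3(n-4)/5$ modes undamped.
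\end{remark}

\subsection{Discussion and related work}

The closest earlier works are \cite{BL} and \cite{BBCL}. From \cite{BL} we take the strategy of proving lower bounds on the time-averaged dissipation. From \cite{BBCL} we take the high-energy rescaling, the logarithmic time scale near unstable equilibria, and the plan of showing that the axes are the only orbits in the kernel of a generic field. That last step was the source of the restriction $J<2n/3$, and it is completed in Section~\ref{sec:generic}.

The earlier thesis of Williamson \cite{Will}, which we know through the accounts in \cite{BL,BBCL}, treats spectrally unstable equilibria under an additional algebraic hypothesis. It also obtains exponential moments for a three-dimensional model. F\"oldes, Glatt-Holtz and Herzog \cite{FGH} showed for Lorenz-63 that existence can depend on whether the noise excites a Jordan block, which is the role of $\sigma$ in \eqref{eq:H}. A single damped mode was known to suffice for randomly modified dynamics: for a random splitting of Lorenz-96 by Herzog and Mattingly \cite{HM}, and for randomly switched generic coefficients in \cite{BBCL}.

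Several of our tools are borrowed. Fisher information bounds for Fokker--Planck equations are classical \cite{BKR}, and they were used to bound Lyapunov exponents of equations like \eqref{eq:SDE} in \cite{BBPS}. The principle behind Lemma~\ref{lem:tight}, that an almost invariant density with bounded gradient constrains the flow, is in the spirit of \cite{CKRZ}. Reducing a generic statement to one example by a closedness argument is standard for algebraic foliations; see \cite{CP}.

Some cases remain outside our results.
\begin{itemize}
\item For singular $\sigma$, Theorem~\ref{thm:general} gives no moments.
\item We do not recover the case of \cite[Theorem 1.2]{BL} in which exactly one of two antipodal equilibria is spectrally unstable.
\item The abstract criterion of \cite{BBCL} assumes H\"ormander's condition, whereas ours assumes $\Pi_u^+\sigma\neq0$.
\item We do not settle Theorem~\ref{thm:generic}(a) with one forced mode, or Lorenz-96 for large $n$ with a bounded number of damped modes.
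\end{itemize}

Below, $c$ and $C$ denote positive constants that may change from line to line. The energy estimates that we need are collected in Appendix~\ref{app}.

\section{Time-averaged coercivity from entropy production}\label{sec:entropy}

This section proves Theorem~\ref{thm:general}. For $\Gamma\ge1$, let $\mathcal M_\Gamma$ be the set of probability measures $\lambda$ on $\R^n$ with finite second moment such that
\begin{align}
\int|Ax|^2\,d\lambda&\le\Gamma^2,\label{eq:M1}\\
\Big|\int\sigma^T\nabla f\,d\lambda\Big|&\le\Gamma\|f\|_{L^2(\lambda)}\quad\text{for all }f\in C_b^1,\label{eq:M2}\\
\Big|\int\Lg f\,d\lambda\Big|&\le2\|f\|_\infty\quad\text{for all }f\in C_b^2 .\label{eq:M3}
\end{align}
Condition \eqref{eq:M2} is the dual form of a bound on the Fisher information in the forced directions. We first show that time averages of the process lie in $\mathcal M_\Gamma$, and then that $\mathcal M_\Gamma$ is tight.

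\subsection{A bound on the Fisher information}

Let $\mu_{a,b}$ be the average of the law of $x_t$ over $t\in[a,b]$. For $x\neq0$ put
\[
m(x)=\frac1{|x|}\int_0^{|x|}\Pt_tD(x)\,dt .
\]

\begin{lemma}\label{lem:fisher}
Suppose that $\nabla\cdot B=0$ on $\ker A$.
\begin{enumerate}[label=(\roman*)]
\item Let $x_0$ be a standard Gaussian independent of $W$. There is $\Gamma$ such that $\mu_{0,T}\in\mathcal M_\Gamma$ for all $T\ge1$.
\item Let $\sigma$ be invertible and $m_*<\infty$. There is $\Gamma$ such that $\mu_{1,K}\in\mathcal M_\Gamma$ whenever $x_0=x$ is deterministic, $K=|x|\ge2$ and $m(x)\le m_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|Ax|^2\le\|A\|D(x)$, condition \eqref{eq:M1} follows from \eqref{eq:energy} in case (i) and from the hypothesis in case (ii). Condition \eqref{eq:M3} follows from It\^o's formula, because the averaging interval has length at least one.

To prove \eqref{eq:M2} we regularize. Replace $B$ by $\eta(|x|/R)B$, where $0\le\eta\le1$ is smooth, compactly supported and equal to one near zero. In case (ii), also replace $x_0$ by a Gaussian with mean $x$ and covariance $\delta I$, where $\delta\le1$. The identity \eqref{eq:energy} still holds. The field $B$ is tangent to spheres, and $\nabla\cdot B$ is a linear function that vanishes on $\ker A$. So the new drift $b$ satisfies
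\[
\nabla\cdot b=\eta\,\nabla\cdot B-\tr A\ge-C(1+|Ax|).
\]

All derivatives of $b$ are bounded and the noise is additive. On bounded time intervals the inverse $\Psi_t$ of the stochastic flow therefore has deterministically bounded derivatives, and $|z|\le C_R(1+|\Psi_t(z)|+\sup_{s\le t}|W_s|)$. Hence the density $\rho_t=\E[\rho_0(\Psi_t)\det\nabla\Psi_t]$ is a positive Schwartz function, locally uniformly in $t$. Set
\[
H(t)=-\int\rho_t\log\rho_t\,dz,\qquad I(t)=\int\frac{|\sigma^T\nabla\rho_t|^2}{\rho_t}\,dz .
\]
Multiply the equation $\partial_t\rho=\frac12\nabla\cdot(\Lambda\nabla\rho)-\nabla\cdot(b\rho)$ by $\log(\rho+\kappa)$, integrate, and let $\kappa\downarrow0$. By monotone and dominated convergence, $H$ is absolutely continuous and
\begin{equation}\label{eq:entropy}
H'=\tfrac12I+\int\rho_t\,\nabla\cdot b\,dz\ \ge\ \tfrac12I-C\big(1+\E|Ax_t|\big).
\end{equation}
Gaussians maximize entropy at given second moment, so $H(t)\le\frac n2\log\E|x_t|^2+C$.

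In case (i), integrating \eqref{eq:entropy} and using \eqref{eq:energy} gives $\int_0^TI\,dt\le CT$.

In case (ii) we have $\E|x_t|^2\le CK^2$ for $t\le K$, so $H(K)\le C\log K$. Stam's inequality \cite{DCT} states that $e^{2H/n}\int|\nabla\rho|^2/\rho\ge2\pi en$. As $\sigma$ is invertible, \eqref{eq:entropy} shows that $h=e^{2H/n}$ satisfies $h'\ge c-CKh$. Thus $h(1)\ge c/K$, that is, $H(1)\ge-C\log K$, uniformly in $\delta$ and $R$. It follows that
\[
\int_1^KI\,dt\le CK+C\int_1^K\E|Ax_t|\,dt .
\]

In both cases, integration by parts and the Cauchy--Schwarz inequality give \eqref{eq:M2} for the regularized time average, with $\Gamma^2$ equal to the time average of $I$. Now let $R\to\infty$ and then $\delta\to0$. The laws of $x_t$ converge weakly and have bounded second moments. So $\E|Ax_t|$ converges, and \eqref{eq:M2} passes to the limit.
\end{proof}

\subsection{Instability implies tightness}

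The idea is as follows. At high energy a measure in $\mathcal M_\Gamma$ is nearly invariant under the conservative flow, so $A\phi_{t/|x|}(x)$ is typically of order one. The measure is also spread out at unit scale in the forced directions. These two facts bound the derivative of $A\phi_{t/|x|}(x)$ in those directions.

\begin{lemma}\label{lem:tight}
If \eqref{eq:H} holds for every invariant probability measure on $\Sigma$, then $\mathcal M_\Gamma$ is tight for every $\Gamma$.
\end{lemma}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put $\chi_j(x)=\chi(|x|/j)$. If the lemma fails, there are $\lambda_j\in\mathcal M_\Gamma$ such that the masses of $\lambda_j'=\chi_j\lambda_j$ are bounded below. Along a subsequence, the images of $\lambda'_j$ under $x\mapsto x/|x|$ converge weakly to a finite measure $\nu\ne0$ on the sphere. By \eqref{eq:M1}, $\nu$ is supported in $\ker A$.

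\emph{Step 1 (invariance).} Let $g$ be bounded, together with its first two derivatives, on $\{|x|\ge1\}$. The function $f=\chi_jg/|x|$ has $C^2$ norm at most $C\|g\|_{C^2}/j$, and $B\cdot\nabla f=\chi_j|x|^{-1}B\cdot\nabla g$. By \eqref{eq:M3} and \eqref{eq:M1},
\begin{equation}\label{eq:almostinv}
\Big|\int|x|^{-1}B\cdot\nabla g\,d\lambda_j'\Big|\le\frac{C_\Gamma}{j}\,\|g\|_{C^2(|x|\ge1)} .
\end{equation}
Taking $g$ homogeneous of degree zero, we find that $\int B\cdot\nabla g\,d\nu=0$ for all smooth $g$ on the sphere. So $\nu$ is $\phi_t$-invariant, and hence supported in $\Sigma$.

\emph{Step 2 (propagation of \eqref{eq:M1}).} Fix $t\in\R$ and unit vectors $a,w\in\R^n$. Define
\[
F_s(x)=a\cdot A\phi_{s/|x|}(x)=|x|\;a\cdot A\phi_s(x/|x|).
\]
This function is smooth for $x\ne0$ and homogeneous of degree one, and $\partial_sF_s=|x|^{-1}B\cdot\nabla F_s$. For $\kappa\ge1$ let $\theta(r)=\kappa\tanh(r/\kappa)$, so that $|\theta(r)|\le\min(|r|,\kappa)$ and $\theta'=1-\theta^2/\kappa^2$. The functions $g=\theta(F_s)^2$ are bounded in $C^2(|x|\ge1)$, uniformly for $|s|\le|t|$. Apply \eqref{eq:almostinv} to them and integrate in $s$ from $0$ to $t$. Since $|F_0|\le|Ax|$, we get
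\begin{equation}\label{eq:propagate}
\limsup_{j\to\infty}\int\theta(F_t)^2\,d\lambda_j'\le\Gamma^2 .
\end{equation}

\emph{Step 3 (the derivative).} Let $h=\sigma w\cdot\nabla F_t$, which is smooth and homogeneous of degree zero. Let $k$ be another such function with $|k|\le1$, and put $f=\chi_jk\,\theta(F_t)$. Then
\[
\sigma w\cdot\nabla f=\chi_jkh\big(1-\theta(F_t)^2/\kappa^2\big)+O(\kappa/j),\qquad
\|f\|_{L^2(\lambda_j)}^2\le\int\theta(F_t)^2d\lambda'_j .
\]
By \eqref{eq:M2} and \eqref{eq:propagate},
\[
\Big|\int kh\,d\nu\Big|\le\Gamma^2+\|h\|_\infty\Gamma^2/\kappa^2 .
\]
Letting $\kappa\to\infty$ and taking the supremum over $k$ gives $\int|h|\,d\nu\le\Gamma^2$.

At a point $u\in\Sigma$, differentiating the time parameter $t/|x|$ in $F_t$ produces a multiple of $AB(\phi_t(u))=\frac{d}{dt}A\phi_t(u)=0$. So $h(u)=a\cdot A\nabla\phi_t(u)\sigma w$. The bound $\Gamma^2$ does not depend on $t$, $a$ or $w$. This contradicts \eqref{eq:H} for the normalization of $\nu$.
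\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:general}}

By Lemmas~\ref{lem:fisher}(i) and \ref{lem:tight}, the measures $\mu_{0,T}$ with $T\geq1$ are tight. The Krylov--Bogoliubov theorem gives a stationary measure.

Now let $\sigma$ be invertible. Uniqueness follows from the Doob--Khasminskii theorem \cite{DPZ}. For the moments we first prove the coercivity estimate
\begin{equation}\label{eq:coercive}
m(x)\to\infty\quad\text{as }|x|\to\infty .
\end{equation}
Suppose that $m$ is bounded along a sequence of initial points with $K=|x|\to\infty$. The corresponding measures $\mu_{1,K}$ are tight by Lemmas~\ref{lem:fisher}(ii) and \ref{lem:tight}. On the other hand, Lemma~\ref{lem:energy}(i) gives $\E\big||x_t|^2-K^2\big|\le CK^{3/2}$ for $t\le K$. So these measures escape to infinity, a contradiction.

Fix an integer $q\ge2$, and let $x_0=x$ with $K=|x|\ge1$. With $Y$ and $N$ as in Lemma~\ref{lem:energy}, write
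\[
|x_K|^2=Y_K-\Delta,\qquad \Delta=2\int_0^KD(x_s)\,ds\in[0,Y_K].
\]
Then $|x_K|^{2q}\le Y_K^q-Y_K^{q-1}\Delta$ and $\E\Delta=2Km(x)$. By Chebyshev's inequality,
\[
\E[\Delta;\,Y_K<K^2/2]\le\tfrac12K^2\,\PP(|N_K|>K^2/2)\le CK .
\]
Therefore
\[
\E|x_K|^{2q}\le K^{2q}+C_qK^{2q-1}-2^{1-q}K^{2q-1}\big(2m(x)-C\big).
\]
By \eqref{eq:coercive}, the right side is at most $K^{2q}-K^{2q-1}$ for large $K$. Let $T(x)=\max(1,|x|)$. Lemma~\ref{lem:energy}(i) also gives $\E\int_0^{T(x)}|x_s|^{2q-2}ds\le CT(x)^{2q-1}$. Hence, for all $x$,
\[
\E|x_{T(x)}|^{2q}+c\,\E\int_0^{T(x)}|x_s|^{2q-2}ds\le|x|^{2q}+C .
\]
Iterate this along the stopping times $\tau_0=0$, $\tau_{k+1}=\tau_k+T(x_{\tau_k})$. Since $\tau_k\ge k$, we obtain
\[
c\,\E\int_0^k|x_s|^{2q-2}ds\le|x|^{2q}+Ck .
\]
The measures $\mu_{0,k}$ thus converge to the unique stationary measure, and that measure has a finite moment of order $2q-2$. \qed

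\subsection{Equilibria and conserved quantities}

We record a way to check \eqref{eq:H}, and an obstruction to existence.

\begin{lemma}\label{lem:equil}
Condition \eqref{eq:H} holds if $\nu$ is carried by equilibria $u$ for which $t\mapsto Ae^{tL_u}\sigma$ is unbounded on $\R$.
\end{lemma}

\begin{proof}
For such $u$ we have $\nabla\phi_t(u)=e^{tL_u}$. Let $f$ be an unbounded entry of $Ae^{tL_u}\sigma$. It is an exponential polynomial, so its translates span a finite-dimensional space. By equivalence of norms on that space,
\begin{equation}\label{eq:exppoly}
|f^{(k)}(t)|\le C_k\int_t^{t+1}|f(s)|\,ds\qquad\text{for all }t\in\R .
\end{equation}
Since $f$ is unbounded, some differential operator with constant coefficients maps it either to $e^{zt}$ with $\operatorname{Re}z\ne0$, or to $(t+z')e^{zt}$ with $\operatorname{Re}z=0$. By \eqref{eq:exppoly}, $\int_t^{t+1}|f|$ tends to infinity in at least one time direction. So $\frac1{2T}\int_{-T}^T\|Ae^{tL_u}\sigma\|\,dt\to\infty$. Now integrate against $\nu$ and apply Fatou's lemma.
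\end{proof}

\begin{lemma}\label{lem:obstruction}
Let $J$ be a symmetric positive semi-definite matrix with $Jx\cdot B(x)\equiv0$, $JA=0$ and $J\sigma\ne0$. Then \eqref{eq:SDE} has no stationary measure.
\end{lemma}

\begin{proof}
The function $Q(x)=x\cdot Jx$ satisfies $\Lg Q=\tr(J\Lambda)>0$ and $|\sigma^T\nabla Q|^2\le CQ$. Choose $g\in C_c^\infty(\R)$ with $g'(0)=1$, and set $f_R=Rg(Q/R)$. Then
\[
\Lg f_R=\tr(J\Lambda)\,g'(Q/R)+\tfrac1{2R}\,g''(Q/R)\,|\sigma^T\nabla Q|^2 .
\]
This is bounded uniformly in $R$ and tends pointwise to $\tr(J\Lambda)$ as $R\to\infty$. Both $f_R$ and $\sigma^T\nabla f_R$ are bounded, so a stationary measure $\mu$ would satisfy $\int\Lg f_R\,d\mu=0$. This contradicts dominated convergence.
\end{proof}

\section{Spectrally unstable equilibria in the kernel}\label{sec:spectral}

This section proves Theorem~\ref{thm:spectral}. For $K\ge1$ and $\eps=1/K$, the process $u_s=K^{-1}x_{s/K}$ solves, with a new Brownian motion,
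\begin{equation}\label{eq:rescaled}
du_s=B(u_s)\,ds-\eps Au_s\,ds+\eps^{3/2}\sigma\,dW_s .
\end{equation}
We show that $u_s$ fails to dissipate within a time $C\log K$ only with probability $1/K$. Repeating the attempt about $K/\log K$ times makes the failure probability exponentially small in $K$, so nothing is lost to the logarithm.

\subsection{Escape estimates}

\begin{lemma}\label{lem:local}
Suppose that $B(u_*)=0$ and $\Pi^+_{u_*}\sigma\ne0$. There are $\delta,\omega,C>0$ such that, for all $\eps\le\delta$, $T\ge1$ and $u_0\in\R^n$,
\[
\PP\Big(\sup_{s\le T}|u_s-u_*|\le\delta\Big)\le C\eps^{-3/2}e^{-\omega T}.
\]
\end{lemma}

\begin{proof}
Write $L=L_{u_*}$, $\Pi^+=\Pi^+_{u_*}$ and $\Pi^-=I-\Pi^+$. Take $\omega>0$ smaller than every positive real part of an eigenvalue of $L$, and put $L'=L-\omega I$. The quadratic form
\[
q(\xi)=\int_0^\infty\big(|e^{-tL'}\Pi^+\xi|^2-|e^{tL'}\Pi^-\xi|^2\big)\,dt
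\]
satisfies $\nabla q(\xi)\cdot L'\xi=|\Pi^+\xi|^2+|\Pi^-\xi|^2\ge|\xi|^2/2$. Hence, for all sufficiently small matrices $E$,
\begin{equation}\label{eq:cone}
\nabla q(\xi)\cdot(L+E)\xi\ge2\omega\,q(\xi).
\end{equation}

The vectors $\int_0^1e^{(1-s)L}\sigma h(s)\,ds$, with $h\in L^2(0,1)$, form the subspace $\sum_kL^k\Ran\sigma$. This subspace is invariant under $\Pi^+$, which is a polynomial in $L$. So we can choose $h$ of norm one whose vector $\xi_*$ is a nonzero element of $\Ran\Pi^+$. In particular $q(\xi_*)>0$. Extend $h$ by zero for $s>1$, and decompose
\[
W_s=\zeta\int_0^sh(r)\,dr+W_s',\qquad\zeta=\int_0^1h\cdot dW .
\]
Then $\zeta$ is a standard Gaussian independent of $W'$.

Fix $W'$. Suppose that the solutions $u^1,u^2$ corresponding to two values $\zeta_1\ne\zeta_2$ both stay within $\delta$ of $u_*$ until time $T$. We have $B(u^1)-B(u^2)=L_{(u^1+u^2)/2}(u^1-u^2)$. So $\xi=(u^1-u^2)/(\eps^{3/2}(\zeta_1-\zeta_2))$ solves
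\[
\dot\xi=(L+E_s)\xi+\sigma h,\qquad\xi_0=0,\qquad\|E_s\|\le C\delta .
\]
Thus $\xi_1=\xi_*+O(\delta)$, and $q(\xi_1)\ge q(\xi_*)/2$ if $\delta$ is small. By \eqref{eq:cone}, $|\xi_T|\ge ce^{\omega T}$. Since $|u^1_T-u^2_T|\le2\delta$, we conclude that $|\zeta_1-\zeta_2|\le C\eps^{-3/2}e^{-\omega T}$. The density of $\zeta$ is bounded, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:escape}
Assume the hypothesis of Theorem~\ref{thm:spectral}(a). There is $C_0$ such that, for small $\eps$, $T=C_0\log(1/\eps)$ and $1/2\le|u_0|\le2$,
\begin{equation}\label{eq:escape}
\PP\Big(\int_0^TD(u_s)\,ds\le\eps^{1/4}\Big)\le\eps .
\end{equation}
If $\Sigma=\emptyset$, then also $\PP\big(\int_0^1D(u_s)\,ds\le c\big)\le Ce^{-c/\eps^3}$.
\end{lemma}

\begin{proof}
Let $G(u)=\int_0^1D(\phi_s(u))\,ds$ and $\mathcal K=\{1/4\le|u|\le4\}$. The function $G$ is real analytic. Orbits are analytic in time, so the zero set $Z$ of $G$ consists of $0$ and the positive multiples of points of $\Sigma$. By the \L ojasiewicz inequality \cite{BM}, there is $\beta>0$ such that
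\begin{equation}\label{eq:loj}
\dist(u,Z)\le CG(u)^\beta\qquad\text{for }u\in\mathcal K .
\end{equation}

Let $T\geq1$ and $w=\eps+\eps^{3/2}\sup_{s\le T}|\sigma W_s|$. The process $v_s=u_s-\eps^{3/2}\sigma W_s$ solves $\dot v=B(v)+O(w)$ as long as $|v|\le3$. Suppose that $wT$ is below a small constant. Since $B$ is conservative, $u_s\in\mathcal K$ for all $s\le T$. Gr\"onwall's lemma gives $|u_{s+r}-\phi_r(u_s)|\le Cw$ for $0\le r\le1$ and $s\le T-1$. Therefore
\begin{equation}\label{eq:Gbound}
G(u_s)\le2\int_s^{s+1}D(u_r)\,dr+Cw^2\qquad\text{for }s\le T-1 .
\end{equation}
If $\Sigma=\emptyset$, then $G\ge c$ on $\mathcal K$. The last assertion then follows from \eqref{eq:Gbound} with $T=1$ and the Gaussian tail of $\sup_{s\leq1}|W_s|$.

To prove \eqref{eq:escape}, note that Lemma~\ref{lem:local} applies at every point of $Z\cap\mathcal K$. Cover this compact set by finitely many balls with centers $u^{(i)}$ and radii $\delta_i/2$, where $\delta_i,\omega_i$ are the constants of that lemma at $u^{(i)}$.

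Let $T=C_0\log(1/\eps)$. For small $\eps$ we have $w\le2\eps$ outside an event of probability $\eps^2$. Suppose that $w\le2\eps$ and $\int_0^TD(u_s)\,ds\le\eps^{1/4}$. By \eqref{eq:loj} and \eqref{eq:Gbound}, $\dist(u_s,Z)\le C\eps^{\beta/4}$ for $s\le T-1$. Since $B$ vanishes on $Z$, it follows that $|B(u_s)|\le C\eps^{\beta/4}$, and so
\[
\sup_{s\le T-1}|u_s-u_0|\le C(\eps^{\beta/4}+\eps)\,T .
\]
The right side tends to zero with $\eps$. Hence, for some $i$, the solution stays within $\delta_i$ of $u^{(i)}$ until time $T-1$. This has probability at most $C\sum_i\eps^{-3/2}e^{-\omega_i(T-1)}$, which is less than $\eps^2$ if $C_0$ is large and $\eps$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spectral}(a)}

Let $t_0$ and $M$ be as in Lemma~\ref{lem:energy}(ii), and let $x_0=x$ and $K=|x|$. In this proof the constants $c,c_1,C$ do not depend on $\gamma\le1$. By It\^o's formula,
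\[
\brak{x_{t_0}}^\alpha\le\brak{x}^\alpha+C-\mathcal I+S,\qquad
\mathcal I=\int_0^{t_0}\brak{x_t}^{\alpha-2}D(x_t)\,dt .
\]
Here $S$ is the terminal value of a martingale with quadratic variation $[S]\le C(\brak{x}+M)^{2\alpha-2}$. The exponential supermartingale inequality and the Cauchy--Schwarz inequality give $\E e^{2\gamma S}\le(\E e^{8\gamma^2[S]})^{1/2}$. Since $M$ has Gaussian tails and $2\alpha-2\le2$, we obtain for small $\gamma$
\begin{equation}\label{eq:ratio}
\frac{\Pt_{t_0}V(x)}{V(x)}\le C\exp\big(C\gamma^2\brak{x}^{2\alpha-2}\big)\,\big(\E e^{-2\gamma\mathcal I}\big)^{1/2}.
\end{equation}
In particular $\Pt_{t_0}V$ is locally bounded. It remains to show that the right side of \eqref{eq:ratio} tends to zero as $K\to\infty$. Let $\Omega_0$ be the event that $K/2\le|x_t|\le2K$ on $[0,t_0]$. For large $K$ we have $\PP(\Omega_0^c)\le2e^{-cK^2}$.

\emph{Case $\alpha=3/2$.} Let $T=C_0\log K$. The interval $[0,t_0]$ contains $\ell=\lfloor t_0K/T\rfloor$ consecutive blocks of length $T/K$. On $\Omega_0$,
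\[
\mathcal I\ge cK^{1/2}\sum_{j=0}^{\ell-1}d_j,\qquad d_j=\int_{jT}^{(j+1)T}D(u_s)\,ds .
\]
Set $X_j=\mathbf 1_{\{1/2\le|u_{jT}|\le2\}}\exp(-2c\gamma K^{1/2}d_j)$. By \eqref{eq:escape} and the Markov property, the conditional expectation of $X_j$ given the path up to time $jT$ is at most $K^{-1}+e^{-2c\gamma K^{1/4}}$. This is at most $2/K$ once $K$ is large in terms of $\gamma$. Hence
\[
\E e^{-2\gamma\mathcal I}\le(2/K)^\ell+\PP(\Omega_0^c)\le Ce^{-c_1K},\qquad c_1=t_0/(2C_0).
\]
The right side of \eqref{eq:ratio} is at most $C\exp(C\gamma^2K-c_1K/2)$, which tends to zero if $\gamma$ is small.

\emph{Case $\alpha=2$.} Use $\lfloor t_0K\rfloor$ blocks of length $1/K$ and the last assertion of Lemma~\ref{lem:escape}. Outside an event of probability $Ce^{-cK^2}$, every block contributes at least $cK$ to $\mathcal I$. So $\E e^{-2\gamma\mathcal I}\le Ce^{-c\gamma K^2}$, which beats the factor $e^{C\gamma^2K^2}$ if $\gamma$ is small.

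This proves \eqref{eq:drift}. The Krylov--Bogoliubov theorem gives an invariant measure for $\Pt_{t_0}$, and its average along the semigroup over $[0,t_0]$ is stationary. For any stationary $\mu$, iterating \eqref{eq:drift} and using Jensen's inequality gives
\[
\int\min(V,R)\,d\mu\le\int\min(2^{-k}V+2C,R)\,d\mu .
\]
Letting $k\to\infty$ and then $R\to\infty$ gives $\int V\,d\mu\le2C$. \qed

\subsection{Optimality of the exponent $3/2$}

We prove Theorem~\ref{thm:spectral}(b) by constructing a subsolution concentrated near the ray through $e$. Write $L=L_e$ and $x=ze+y$ with $y\perp e$, and let $\Pi$ be the orthogonal projection onto $e^\perp$. We have $Le=2B(e)=0$, and differentiating $x\cdot B(x)=0$ at $e$ gives $L^Te=0$. So $L$ commutes with $\Pi$, and $B(x)=zLy+B(y)$.

Put $\Lambda'=\Pi\Lambda\Pi$. Since $e\in\Ran\sigma$, the matrices $\Lambda$ and $ee^T+\Lambda'$ have the same range. Hence $\Lambda\ge c_0(ee^T+\Lambda')$ for some $c_0>0$. Fix $\beta>\|L\|$. By hypothesis the Gramian
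\[
2c_0\int_0^\infty e^{-t(L+\beta)}\Lambda'e^{-t(L+\beta)^T}dt
\]
is positive definite on $e^\perp$. Its inverse $Q$ on $e^\perp$ satisfies
\begin{equation}\label{eq:riccati}
2c_0Q\Lambda'Q-QL-L^TQ=2\beta Q .
\end{equation}

For large parameters $\gamma$ and $R$, define
\[
\Phi=\gamma z^{3/2}-z\,y\cdot Qy,\qquad\mathcal O=\{z>0,\ \Phi>R\}.
\]
On $\mathcal O$ we have $z\ge(R/\gamma)^{2/3}$ and $y\cdot Qy\le\gamma z^{1/2}$. Therefore $\frac12\gamma z^{1/2}\le\partial_z\Phi\le\frac32\gamma z^{1/2}$, while $\nabla_y\Phi=-2zQy$. With $C$ independent of $\gamma$ and $R$, it follows that on $\mathcal O$
\begin{align*}
\tfrac12\nabla\Phi\cdot\Lambda\nabla\Phi&\ge\tfrac18c_0\gamma^2z+2c_0z^2\,y\cdot Q\Lambda'Qy,\\
(B(x)-Ax)\cdot\nabla\Phi&\ge-z^2\,y\cdot(QL+L^TQ)y-C|y|^2\big(\gamma z^{1/2}+z|y|+z\big),\\
\tfrac12\Lambda:\nabla^2\Phi&\ge-C(z+|y|).
\end{align*}
Adding these and using \eqref{eq:riccati} gives
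\[
e^{-\Phi}\Lg e^\Phi\ge\tfrac18c_0\gamma^2z-C(z+|y|)
+z^2\Big(2\beta\,y\cdot Qy-C|y|^2\,\frac{\gamma z^{-1/2}+|y|+1}{z}\Big).
\]
Recall that $|y|^2\le C\gamma z^{1/2}$ on $\mathcal O$. Choosing first $\gamma$ and then $R$ large, we obtain $\Lg e^\Phi\ge e^\Phi$ on $\mathcal O$.

Let $F=(e^\Phi-e^R)^3$ on $\mathcal O$ and $F=0$ elsewhere. Then $F\in C^2(\R^n)$, $0\le F\le e^{3\gamma|x|^{3/2}}$, and $\Lg F\ge F$ by convexity. Lemma~\ref{lem:energy}(ii) shows that $\sup_{t\le t_0}F(x_t)$ is integrable. So $e^{-t}F(x_t)$ is a submartingale on $[0,t_0]$, and $\Pt_{t_0}F\ge e^{t_0}F$. A stationary measure $\mu$ therefore satisfies $\int F\,d\mu\ge e^{t_0}\int F\,d\mu$. If $\mu$ has full support, this integral is positive, and hence infinite. The claim follows with $\gamma'=3\gamma$. \qed

\section{Generic nonlinearities with one damped mode}\label{sec:generic}

Suppose that $B\in\mathcal C_n$ and $B(e_j)=0$ for all $j$. Then no component of $B$ contains a square. Comparing coefficients in $x\cdot B(x)=0$ shows that $B_i$ does not depend on $x_i$, and that the coefficients of $x_jx_k$ in $B_i$, $x_ix_k$ in $B_j$ and $x_ix_j$ in $B_k$ sum to zero. So $\mathcal B_n$ is the span of the fields
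\[
R_{ijk}(x)=x_k(x_je_i-x_ie_j),\qquad i,j,k\text{ distinct}.
\]

\subsection{Orbits in a coordinate hyperplane}

We work first over $\C$. For a homogeneous quadratic field $B$ on $\C^n$, let $Z_i(B)\subset\mathbb{CP}^{n-1}$ be the set of $[x]$ such that the $i$th coordinate vanishes identically along the local solution of $\dot x=B(x)$ through $x$. It is the common zero set of the polynomials $(B\cdot\nabla)^kx_i$, $k\ge0$. These are homogeneous in $x$ and polynomial in $B$.

\begin{lemma}\label{lem:finite}
Let $n\ge2$, and let $\mathcal V$ be a complex vector space of homogeneous quadratic fields on $\C^n$ that contains all the $R_{ijk}$. For $B$ outside a proper algebraic subset of $\mathcal V$, the sets $Z_1(B),\dots,Z_n(B)$ are finite.
\end{lemma}

\begin{proof}
It suffices to find, for each $i$, one $B_0$ in the complex span of the fields $R_{jkl}$ with $Z_i(B_0)$ finite. To see this, choose a hyperplane $H$ that misses $Z_i(B_0)$. The projection $\mathcal V\times H\to\mathcal V$ maps algebraic sets to algebraic sets, because $H$ is projective \cite{Harris}. So the fields $B$ with $Z_i(B)\cap H\ne\emptyset$ form an algebraic subset of $\mathcal V$, and this subset omits $B_0$. For $B$ outside it, $Z_i(B)$ is finite, since a projective variety of positive dimension meets every hyperplane.

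We construct $B_0$ by induction on $n$. By symmetry we may take $i=n$. For $n=2$ the set $Z_2(0)$ is a single point. Let $n\ge3$, and write $x=(x',x_n)$. By the lemma in dimension $n-1$, the span of the fields $R_{jkl}$ on $\C^{n-1}$ contains a field $B'$ for which both $Z_{n-2}(B')$ and $Z_{n-1}(B')$ are finite. Put
\[
B_0(x)=(B'(x'),0)+x_{n-2}\,(x_{n-1}e_n-x_ne_{n-1}).
\]
Along a solution with $x_n\equiv0$, we have $\dot x'=B'(x')$ and $x_{n-2}x_{n-1}=\dot x_n\equiv0$. By analyticity one of the two factors vanishes identically. So $Z_n(B_0)$ is contained in $Z_{n-2}(B')\cup Z_{n-1}(B')$, and is finite.
\end{proof}

A nonzero polynomial on the complexification of a real vector space does not vanish at all real points. So the conclusion of Lemma~\ref{lem:finite} is generic in both $\mathcal B_n$ and $\mathcal C_n$. If it holds and $\ker A$ lies in a coordinate hyperplane, then $\Sigma$ is finite. A finite set that is invariant under a flow consists of equilibria, so it remains to locate these.

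\begin{lemma}\label{lem:axes}
Let $n\ge4$. Generic $B\in\mathcal B_n$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item Every equilibrium that lies in a coordinate hyperplane lies on a coordinate axis.
\item For each $k$, both $L_{e_k}$ and $L_{-e_k}=-L_{e_k}$ have an eigenvalue with positive real part.
\item For $j\ne k$, the vectors $L_{e_k}^\ell e_j$, $\ell\ge0$, span $e_k^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $x$ be a unit vector whose support $S$ has $s$ elements, with $2\le s<n$. The vectors $R_{ijk}(x)$ with $i\notin S$ and $j,k\in S$ span $\R^{S^c}$. If $s\ge3$, those with $i,j,k\in S$ span $x^\perp\cap\R^S$. So the linear map $B\mapsto B(x)$ has rank $n-1$ if $s\ge3$, and rank at least $n-2$ if $s=2$. In both cases the rank is at least $s$.

The unit vectors with support $S$ form a set of dimension $s-1$. Hence the semialgebraic set of pairs $(B,x)$ with $B(x)=0$ has dimension less than $\dim\mathcal B_n$. Its projection to $\mathcal B_n$ lies in a proper algebraic subset \cite{BCR}.

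(ii) and (iii). The matrix $L_{e_k}$ annihilates $e_k$, maps into $e_k^\perp$ and has zero diagonal. For $B=R_{ikj}$ it equals $e_ie_j^T$. So its restriction to $e_k^\perp$ can be any matrix with zero diagonal, of size $n-1\ge3$. The matrix of an $(n-1)$-cycle satisfies (iii), and the matrix of a $3$-cycle satisfies $\tr L_{e_k}^3\ne0$. Both conditions say that a polynomial in $B$ is nonzero, so both are generic.

Finally, suppose that (ii) fails. Since $\tr L_{e_k}=0$, all eigenvalues of $L_{e_k}$ are then imaginary. So $\tr L_{e_k}^3$ is both real and imaginary, and must vanish.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generic}}

\emph{Part (a).} Let $B$ satisfy the conclusions of Lemmas~\ref{lem:finite} and \ref{lem:axes}. Then $\Sigma$ consists of points $u=\pm e_k$. At such a point $\Pi_u^+\ne0$ and $\Pi_u^+e_k=0$. One of the two forced vectors differs from $e_k$, and by Lemma~\ref{lem:axes}(iii) it is not annihilated by $\Pi_u^+$. So Theorem~\ref{thm:spectral}(a) applies and gives \eqref{eq:drift}. Here $\Sigma\neq\emptyset$ need not hold, but the proof of \eqref{eq:drift} with $\alpha=3/2$ is valid in either case.

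Next we check smoothing and irreducibility. Write $L=L_{e_i}$. For a constant vector field $v$, the double bracket of the drift with $v$ and $e_i$ is the constant field $\pm Lv$. By Lemma~\ref{lem:axes}(iii), the parabolic H\"ormander condition holds everywhere. So $\Pt_t$ has a jointly continuous density for $t>0$ \cite{IK}.

For irreducibility we use the usual saturation argument of control theory. Let $\mathcal G$ be the set of maps that are locally uniform limits, as $\tau\to0$, of time-$\tau$ maps of the control system $\dot x=B(x)-Ax+\sigma h(t)$. The set $\mathcal G$ is closed under composition and contains the translations along $e_i$ and $e_j$.

Given $s\in\R$, translate by $re_i$, run the uncontrolled system for time $s/r>0$, and translate back. Since $B(e_i)=0$, letting $|r|\to\infty$ shows that $\mathcal G$ contains the time-$s$ map of $\dot x=Lx-Ae_i$. Conjugating by this affine map gives the translations along $e^{sL}e_j$. These vectors and $e_i$ span $\R^n$, so $\mathcal G$ contains all translations. Solutions depend continuously on the Brownian path, and Wiener measure has full support. Hence $\Pt_t(x,O)>0$ for all $t>0$, all $x$ and all nonempty open sets $O$.

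Continuity of the density and irreducibility give a minorization of $\Pt_{t_0}$ on every compact set \cite[Lemma 2.3]{MSH}. Together with \eqref{eq:drift}, Harris' theorem \cite{HaM} gives a unique stationary measure $\mu$ and the bound $\|\Pt_{kt_0}(x,\cdot)-\mu\|_{TV}\le Ce^{-ck}V(x)$. The total variation distance to $\mu$ is nonincreasing in time, so the bound extends to all $t$. Irreducibility also shows that $\mu$ has full support. If $Ae_i=0$, Theorem~\ref{thm:spectral}(b) applies with $e=e_i$.

\emph{Part (b).} The class $\mathcal C_n$ is invariant under rotations, so we may assume that $\ker A\subset\{x_n=0\}$. By Lemma~\ref{lem:finite}, for generic $B$ the set $\Sigma$ consists of equilibria. At a point $x$ with no zero coordinate, the vectors $R_{ijk}(x)$ span $x^\perp$. By rotation invariance, the map $B\mapsto B(x)$ on $\mathcal C_n$ has rank $n-1$ at every $x\ne0$. The unit sphere of $\{x_n=0\}$ has dimension $n-2$. By the dimension count in Lemma~\ref{lem:axes}(i), generic $B$ has no equilibrium on it. So $\Sigma=\emptyset$, and Theorem~\ref{thm:spectral}(a) applies with $\alpha=2$. \qed

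\section{Lorenz-96 with a high-dimensional kernel}

This section proves Theorem~\ref{thm:L96}. The field \eqref{eq:L96} is divergence free, since $B_j$ does not depend on $x_j$. For part (a) we verify the hypothesis of Lemma~\ref{lem:equil} and apply Theorem~\ref{thm:general}.

\emph{Step 1 ($\Sigma$ consists of equilibria).} Let $x(t)$ be an orbit in $\Sigma$, and let $S\subset U$ be the set of $j$ with $x_j\not\equiv0$. Suppose that $k\in S$ and $k+1\notin S$. Then
\[
0=\dot x_{k+1}=x_k(x_{k+2}-x_{k-1}),
\]
so $x_{k+2}\equiv x_{k-1}$ by analyticity. Since $\{k-1,k,k+2\}\not\subset U$, both of these functions vanish.

Every maximal run of consecutive elements of $S$ has a right endpoint. So every run has length one, and any two elements of $S$ are at distance at least three. All monomials in \eqref{eq:L96} then vanish on the orbit, which is therefore an equilibrium $u$ with support $S$.

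\emph{Step 2 (growth of a damped mode).} Since $U$ omits four consecutive indices, there is $k\in S$ with $k-1,\dots,k-4\notin S$. By Step 1, also $k+1,k+2\notin S$. The linearized equation is
\[
\dot\xi_j=(u_{j+1}-u_{j-2})\xi_{j-1}+u_{j-1}(\xi_{j+1}-\xi_{j-2}).
\]
In particular,
\begin{equation}\label{eq:L96lin}
\dot\xi_{k-2}=0,\quad
\dot\xi_{k-1}=u_k\xi_{k-2},\quad
\dot\xi_{k+1}=u_k(\xi_{k+2}-\xi_{k-1}),\quad
\dot\xi_{k+2}=(u_{k+3}-u_k)\xi_{k+1}.
\end{equation}
Take $\xi(0)=e_{k-2}\in\Ran\sigma$. Then $\xi_{k-1}(t)=u_kt$ is unbounded.

Suppose that $A\xi(t)$ is bounded on $\R$, so that $\xi_j$ is bounded for every $j\notin U$. Then $k-1\in U$. It follows that $k+2\notin U$, so $\xi_{k+2}$ is bounded. Recall from \eqref{eq:exppoly} that a bounded exponential polynomial has a bounded derivative. If $u_{k+3}=0$, the last equation in \eqref{eq:L96lin} shows that $\xi_{k+1}$ is bounded. If $u_{k+3}\ne0$, then $k,k+3\in U$, so $k+1\notin U$, and again $\xi_{k+1}$ is bounded. The third equation in \eqref{eq:L96lin} now shows that $\xi_{k-1}$ is bounded, a contradiction. Hence $Ae^{tL_u}\sigma$ is unbounded, and part (a) follows.

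\emph{Part (b).} For $n=6$, a direct computation gives
\[
B_0-B_3=(x_1-x_4)(x_2+x_5),\qquad B_2+B_5=-(x_1-x_4)(x_0-x_3).
\]
So $B$ conserves $(x_0-x_3)^2+(x_2+x_5)^2$. (We claim no novelty for this identity; see \cite{KE} for additional first integrals of related small systems.) By cyclic symmetry we may assume that the damped mode is $x_1$, which does not appear in this quadratic form. Lemma~\ref{lem:obstruction} then applies. \qed

\appendix
\section{Energy estimates}\label{app}

\begin{lemma}\label{lem:energy}
Let $x_0$ be deterministic, and put $K=\max(1,|x_0|)$. The constants below do not depend on $x_0$.
\begin{enumerate}[label=(\roman*)]
\item Let $N_t=2\int_0^tx_s\cdot\sigma\,dW_s$ and $Y_t=|x_0|^2+t\tr\Lambda+N_t$. Then $|x_t|^2=Y_t-2\int_0^tD(x_s)\,ds$. For $t\le K$ and integers $q\ge1$,
\[
\E Y_t^q\le|x_0|^{2q}+C_qK^{2q-1},\qquad\E N_t^2\le CK^3 .
\]
\item Let $t_0=(1+8\|A\|)^{-1}$. There is a random variable $M\ge0$ with $\PP(M>r)\le2e^{-cr^2}$ such that $\sup_{t\le t_0}\brak{x_t}\le\brak{x_0}+C+M$. If $K$ is large and $M\le K/8$, then $K/2\le|x_t|\le2K$ for all $t\le t_0$.
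\end{enumerate}
\end{lemma}

\begin{proof}
(i) The identity is It\^o's formula combined with $x\cdot B(x)=0$. It gives $|x_t|^2\le Y_t$, so $d[N]_t\le CY_t\,dt$. It\^o's formula for $Y^q$, localization and Fatou's lemma yield
\[
\E Y_t^q\le|x_0|^{2q}+C_q\int_0^t\E Y_s^{q-1}\,ds .
\]
The first bound follows by induction on $q$, and the second from the It\^o isometry.

(ii) It\^o's formula gives
\[
d\brak{x_t}=\big(-D(x_t)/\brak{x_t}+O(1)\big)\,dt+d\tilde N_t,\qquad d[\tilde N]_t\le\|\sigma\|^2dt,
\]
where $\tilde N$ is a martingale. Let $M=\sup_{t\le t_0}|\tilde N_t|$. The tail bound is the exponential martingale inequality, and the upper bound follows from $D\ge0$. If $M\le K/8$ and $K$ is large, then $\brak{x_t}\le2K$ on $[0,t_0]$. Since $D(x)/\brak{x}\le\|A\|\brak{x}$, we also get
\[
\brak{x_t}\ge K-2K\|A\|t_0-K/8-C\ge5K/8-C .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BBCL} J.~Bedrossian, A.~Blumenthal, K.~Callis and K.~Liss, \emph{Existence of stationary measures for partially damped SDEs with generic, Euler-type nonlinearities}, arXiv:2407.16592.
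\bibitem{BBPS} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith, \emph{A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations}, Invent. Math. 227 (2022).
\bibitem{BL} J.~Bedrossian and K.~Liss, \emph{Stationary measures for stochastic differential equations with degenerate damping}, Probab. Theory Related Fields (2024), 101--178. Theorem numbers refer to arXiv:2206.02240.
\bibitem{BM} E.~Bierstone and P.~Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).
\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{BKR} V.~Bogachev, N.~Krylov and M.~R\"ockner, \emph{Regularity of invariant measures: the case of non-constant diffusion part}, J. Funct. Anal. 138 (1996).
\bibitem{CKRZ} P.~Constantin, A.~Kiselev, L.~Ryzhik and A.~Zlato\v s, \emph{Diffusion and mixing in fluid flow}, Ann. of Math. 168 (2008).
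\bibitem{CP} S.~C.~Coutinho and J.~V.~Pereira, \emph{On the density of algebraic foliations without algebraic invariant sets}, J. Reine Angew. Math. 594 (2006).
\bibitem{DPZ} G.~Da Prato and J.~Zabczyk, \emph{Ergodicity for Infinite Dimensional Systems}, Cambridge University Press, 1996.
\bibitem{DCT} A.~Dembo, T.~Cover and J.~Thomas, \emph{Information theoretic inequalities}, IEEE Trans. Inform. Theory 37 (1991).
\bibitem{FGH} J.~F\"oldes, N.~Glatt-Holtz and D.~Herzog, \emph{Sensitivity of steady states in a degenerately-damped stochastic Lorenz system}, arXiv:2009.08429.
\bibitem{HaM} M.~Hairer and J.~Mattingly, \emph{Yet another look at Harris' ergodic theorem for Markov chains}, in Seminar on Stochastic Analysis, Random Fields and Applications VI, Birkh\"auser, 2011.
\bibitem{Harris} J.~Harris, \emph{Algebraic Geometry: A First Course}, Springer, 1992.
\bibitem{HM} D.~Herzog and J.~Mattingly, \emph{Phase space contraction of degenerately damped random splittings}, Probab. Math. Phys. 6 (2025), 733--775.
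\bibitem{IK} K.~Ichihara and H.~Kunita, \emph{A classification of the second order degenerate elliptic operators and its probabilistic characterization}, Z. Wahrsch. Verw. Gebiete 30 (1974).
\bibitem{KE} J.~Kerin and H.~Engler, \emph{On the Lorenz '96 model and some generalizations}, arXiv:2005.07767.
\bibitem{MSH} J.~Mattingly, A.~Stuart and D.~Higham, \emph{Ergodicity for SDEs and approximations: locally Lipschitz vector fields and degenerate noise}, Stochastic Process. Appl. 101 (2002).
\bibitem{Will} B.~Williamson, \emph{On SDEs with partial damping inspired by the Navier--Stokes equations}, Ph.D. thesis, Duke University, 2019.
\end{thebibliography}

\end{document}
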